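\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx,amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\hb}{\bar h}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[Perfect matchings in almost quadratic time]
{Adaptive importance sampling for estimating the number of perfect matchings in almost quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

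\begin{abstract}
We estimate the number of perfect matchings of any bipartite graph with $n$ vertices on each side, and more generally the permanent of a nonnegative matrix, to relative error $\eps$ in time $n^{2+o(1)}+\Ot(n^2\eps^{-2})$. The best previous bound was $\Ot(n^3\eps^{-2})$, and the exponent $2$ cannot be lowered. The algorithm learns one parameter per vertex and then makes a single run of a sequential importance sampler.
\end{abstract}

\maketitle

\section{Introduction}

Sequential importance sampling estimates a large sum by a product of random correction factors. Diaconis and Kolesnik \cite{DK} analyzed it for perfect matchings in several families of banded bipartite graphs. Their basic algorithms need exponentially many samples. They also found ``almost perfect'' variants, which need a bounded number, but these are tuned using the asymptotics of the quantity being estimated. They suggested that adaptive algorithms, which learn the tuning, might run in sub-exponential time. Their benchmark was the $\Ot(n^7)$ Markov chain algorithm of \cite{JSV,BSVV}.

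We show that a suitable tuning can be learned for every bipartite graph, in about the time needed to read its adjacency matrix.

\subsection{Setup}

Let $A$ be a nonnegative $n\times n$ matrix with rows $U$ and columns $V$. Its positive entries are the edges of a bipartite graph on $W=U\cup V$. The permanent $\per A$ is the sum, over perfect matchings $M$, of $\prod_{e\in M}A_e$. For a $0/1$ matrix it counts the perfect matchings.

We assume that $|\log A_e|\le n^{O(1)}$ on all edges, as is the case for rational entries of polynomial length. Arithmetic operations, exponentials, logarithms and uniform random numbers have unit cost. The notation $\Ot$ hides powers of $\log(n/\eps)$.

\subsection{Results}

\begin{thm}\label{T_main}
There is a randomized algorithm which, given $A$ and $\eps\in(0,1)$, runs in time
\[
n^{2+o(1)}+\Ot(n^2\eps^{-2})
\]
and returns $T$ such that $\P(|T-\per A|\le\eps\per A)\ge3/4$.

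The first term is spent on a learning phase that does not depend on $\eps$. If $\per A>0$, this phase succeeds with probability $1-o(1)$. Perfect matchings can then be sampled in proportion to their weights, within total variation distance $\eps$, in expected time $\Ot(n^2)$ each.
\end{thm}

The exponent is optimal, even for $0/1$ matrices. Take a matrix with a $k\times(n-k+1)$ block of zeros, $k=\lfloor n/2\rfloor$, and ones elsewhere. Its permanent is zero, and becomes positive if any entry of the block is changed to $1$. So $\Omega(n^2)$ entries must be read.

One ingredient concerns the following {\it assignment chain}. There are $n$ particles and at most $n+1$ sites. Particle $u$ has its own distribution $B_u$ on the sites. When it is one of $k$ particles at site $v$, it resamples its position from $B_u$ at rate $r_v(k)$.

\begin{thm}\label{T_mix}
Suppose that each $r_v(k)$ is nondecreasing in $k$ and lies in $[\gamma,1]$, and let $0<\xi<1/2$. From any initial state, the assignment chain is within total variation distance $\xi$ of stationarity after time $O(\gamma^{-1}\log^2(n/\gamma\xi))$.
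\end{thm}

\subsection{Discussion}

\subsubsection{Comparing algorithms}
The first polynomial approximation scheme for the permanent is due to Jerrum, Sinclair and Vigoda \cite{JSV}. The running time was lowered to $\Ot(n^7)$ in \cite{BSVV}, to $\Ot(n^6)$ in \cite{CVY}, and to $\Ot(n^3\eps^{-2})$ by Chen, Guo, Vigoda and Yang \cite{CGVY}, which is the closest earlier work. Given suitable weights, they sample in time $\Ot(n^2)$, but they learn the weights at $\Ot(n)$ successive temperatures. For sequential importance sampling, polynomial bounds were known for banded graphs \cite{DK,Tsao} and for dense graphs \cite{ADRS}.

\subsubsection{How the tuning is learned}
We allow unmatched vertices, and tune their weights by a vector of {\it prices}. The Kullback--Leibler divergence of the target from the relaxed measure, which governs sample size in importance sampling \cite{CD}, is a convex function $\Psi$ of the prices. We halve it $O(\log n)$ times. When $\Psi\le H$, we work with about $H$ unmatched vertices, a sample costs about $n^2/H$, and good prices exist within distance about $H$. We can thus afford $H$ steps of an accelerated stochastic gradient method.

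There are two difficulties. First, the usual bounds on gradient noise would require $H^2$ steps. However, the difference between two samples is a flow on an observable graph, and we add this graph to the regularizer. The total noise is then almost that of one step (Lemma~\ref{L_energy}). Second, a step cannot afford to read the matrix. We make the optimizer pay for the entries that have to be read again (Lemma~\ref{L_table}).

\subsubsection{Related works}
Assignment chains were used for the permanent in \cite{CGVY}, where the spectral gap is obtained by the Bochner method (see \cite{BCDP}). Theorem~\ref{T_mix} comes from keeping the second-order term in that computation and iterating. This gives super-Poincar\'e inequalities \cite{Wang}, which Miao and Yin \cite{MY} obtained by a different argument for matchings at fixed activity.

Our uses of alternating paths descend from \cite{HL,JS}. The optimizer combines anytime averaging and optimism \cite{Cut,JRGS} with an accumulated regularizer \cite{DHS}. Lemma~\ref{L_energy} is a time-dependent relative of the localization of electrical flows \cite{SRS}, and uses heat kernel entropy in the spirit of \cite{GNS}. Detecting changed edges through an expander decomposition is an idea from \cite{BLN}.

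\subsubsection{Limitations}
Our sampler is sequential in the sense of annealed importance sampling \cite{Neal,SVV}. It passes through a sequence of measures, with Markov moves in between, and does not match the vertices one at a time. Unlike \cite{CGVY}, we bound the magnitudes of the entries. The factor $n^{o(1)}$ comes only from minimum cost flow. We make no claim of practicality.

\section{Background}

Throughout, $n$ is large and $C,c$ are positive constants that may change from line to line. {\it With high probability} means with probability $1-n^{-C}$, for any prescribed $C$. The quantities we average are polynomially bounded, so we suppress the contributions of such exceptional events, and of numerical errors of size $n^{-C}$.

We use three published algorithms, each correct with high probability.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A_flow} A minimum cost flow on $N$ arcs with polynomially bounded integer data can be found in time $N^{1+o(1)}$ \cite{CKL}. So can optimal dual potentials, by a shortest path computation in the residual graph \cite{BNW}.
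\item\label{A_sparse} Given a weighted graph with $O(n)$ vertices, $N$ edges and Laplacian $L$, one can find in time $\Ot(N\xi^{-2})$ a graph with $\Ot(n\xi^{-2})$ edges whose Laplacian satisfies $L\preceq L'\preceq(1+\xi)L$ \cite{SS}.
\item\label{A_exp} For some $\phi\ge(\log n)^{-O(1)}$, the edges of a graph on $O(n)$ vertices can be kept partitioned into pieces of conductance at least $\phi$, having $O(n\log n)$ vertices in total. Insertions and deletions may be chosen adaptively and take amortized time $\Ot(1)$. The partition changes only by deleting edges from pieces, and by removing or creating whole pieces \cite{SW,BBG}.
\end{enumerate}

Using \ref{A_flow} we first test whether $\per A>0$, and from now on we assume that it is.

\section{Pointed matchings}

\subsection{The relaxed measure}

Call a vertex {\it free} if it is unmatched. A {\it pointed matching} $\omega$ is a matching $M$ in which each free vertex points to itself or to a neighbor. Put $h(\omega)=n-|M|$. Each free row puts a charge $+1$, and each free column a charge $-1$, on the vertex to which it points. Let $q(\omega)\in\R^W$ be the net charge. Let $a(\omega)$ be the product of the entries of $A$ over the edges of $M$ and the pointers between distinct vertices.

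For prices $\theta\in\R^W$ and $t>0$, give $\omega$ the weight
\[
t^{2h(\omega)}a(\omega)e^{\ip{\theta,q(\omega)}}.
\]
Let $Z$ be the total weight and $\mu=\mu_{\theta,t}$ the associated probability measure. Define
\[
\Psi_t(\theta)=\log(Z/\per A)=-\log\mu(h=0)\ge0.
\]
This is convex in $(\theta,\log t)$ and increasing in $t$. Write $\hb=\E h$, and let $\pi_w^\pm$ be the expected numbers of positive and negative charges at $w$. Then $\nabla\Psi_t=\pi^+-\pi^-$.

The {\it slack} of an edge $e=uv$, with $u\in U$, is $s_e=\theta_u-\theta_v-\log A_e$. Put $d_w=1+\sum_{e\ni w}e^{-s_e}$. Given $M$, the pointers are independent. A free vertex $w$ points to itself with probability $1/d_w$, and along $e$ with probability $e^{-s_e}/d_w$.

Summing over pointers, a free row has weight $x_u=te^{\theta_u}d_u$ and a free column has weight $x_v=te^{-\theta_v}d_v$. Hence the law of $M$, also denoted by $\mu$, is proportional to $\prod_{e\in M}\lambda_e$, where
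\begin{equation}\label{E_lambda}
t^2\lambda_{uv}=\frac{e^{-s_{uv}}}{d_ud_v}.
\end{equation}
This is the probability that $u$ points to $v$ and $v$ points to itself, when both are free. It is also that probability with $u$ and $v$ interchanged. In particular $t^2\sum_{e\ni w}\lambda_e\le1$ for every $w$.

Superimposing two pointed matchings $\omega,\omega'$ gives alternating cycles and $h(\omega)+h(\omega')$ paths. Here a vertex that is free in both counts as a trivial path. Each path $P$ has a pointer at each end. One of these contributes $+1$ to $q(\omega)-q(\omega')$ and the other $-1$. Thus
\begin{equation}\label{E_dipole}
q(\omega)-q(\omega')=\sum_Pb_P,
\end{equation}
where each {\it dipole} $b_P$ is a difference of two unit vectors. Exchanging a component, with its pointers, between $\omega$ and $\omega'$ preserves the product of their weights.

Let $1_w$ indicate that $w$ is free, and put $p_w=\E1_w$.

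\begin{lem}\label{L_basic}
The following hold for all $\theta$ and $t$.
\begin{enumerate}[label=(\roman*),nosep]
\item $\hb\le\Psi_t$, $\;\Psi_{2t}\le\Psi_t+3\hb$ and $\E e^h\le e^{2\hb}$.
\item $\pi_w^+\pi_w^-\le t^2$, and hence $\hb\le2nt+\|\nabla\Psi_t\|_1$.
\item Moving $\theta$ by $r$ in $\ell_\infty$ changes each $\pi_w^\pm$ by a factor at most $e^{4r}$.
\item There are $j$ or more positive charges at $w$ with probability at most $(\pi_w^+)^j/j!$, and likewise for negative charges.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M,M'$ be independent and let $P$ be the component of a vertex $a$. Exchanging $P$ shows that
\[
\Cov(1_a,1_w)=\E[1_w(M)-1_w(M\oplus P);\ a\text{ is free in $M$ but not in }M'].
\]
For $w\ne a$ the integrand vanishes unless $w$ is the other end of $P$. So the covariance is nonnegative if $a,w$ are on opposite sides, and nonpositive otherwise. Also $\sum_w|\Cov(1_a,1_w)|\le2p_a$.

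It follows that $h$ has variance at most $\hb$, so $\hb/t^2$ is nonincreasing in $t$. Integrating $d\Psi_t/d\log t^2=\hb$ gives (i). For a column $v$, by \eqref{E_lambda},
\[
\pi_v^+\pi_v^-=t^2\sum_u\lambda_{uv}p_up_v\le t^2\sum_u\lambda_{uv}\E[1_u1_v]=t^2(1-p_v).
\]
Rows are symmetric. So $\pi_w^+\le t+|\pi^+_w-\pi_w^-|$, and summing gives (ii).

In (iii), each $\log x_w$ moves by at most $r$. So each $\log p_a$ moves by at most $2r$, as does the logarithm of each pointer probability. For (iv), conditioning rows to be free amounts to deleting them. Negative correlation in the smaller graphs shows that a set of rows is free with probability at most $\prod p_u$. Now take a union bound.
\end{proof}

For fixed $t$, write $\Br(\zeta,\theta)=\Psi_t(\zeta)-\Psi_t(\theta)-\ip{\nabla\Psi_t(\theta),\zeta-\theta}\ge0$.

\begin{lem}\label{L_breg}
Let $\omega\sim\mu_{\theta,t}$ and $\omega'\sim\mu_{\theta',t}$ be independent, with $\|\theta-\theta'\|_\infty\le1$. Then for every $\zeta$,
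\[
\E\sum_P|\ip{\zeta-\theta,b_P}|\le C(\Br(\zeta,\theta)+\Psi_t(\theta)).
\]
\end{lem}

\begin{proof}
Put $\psi=\zeta-\theta$, so that $\Br(\zeta,\theta)=\log\E e^{\ip{\psi,q-\E q}}$ for $q=q(\omega)$. Condition on the pair $(\omega,\omega')$ up to exchanges of components. The two states of the different paths are then independent, with odds $e^{\pm\ip{\theta-\theta',b_P}}$. So each state has probability at least $c=1/(1+e^2)$. The two states of $P$ give values of $\ip{\psi,q}$ that differ by $\ip{\psi,b_P}$. The logarithm of the centered exponential moment of this contribution is therefore at least $c|\ip{\psi,b_P}|+\log c$. Apply Jensen's inequality to remove the conditioning. The expected number of paths is $O(\Psi_t(\theta))$, by Lemma~\ref{L_basic}.
\end{proof}

\subsection{Good prices}

Call $\theta$ {\it normal} if all $d_w\le2$. The set $\cN$ of normal prices is convex, and on it all slacks are nonnegative. Define $N(\theta)_u=\theta_u+\log d_u$ for rows and $N(\theta)_v=\theta_v-\log d_v$ for columns. Then $N(\theta)\in\cN$. The map $N$ is $1$-Lipschitz in $\ell_\infty$ and moves normal prices by at most $\log2$. Comparing the weights $x_w$ gives
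\begin{equation}\label{E_N}
\Psi_{t/2}(N(\theta))\le\Psi_t(\theta).
\end{equation}
From now on, put $\delta=(\log n)^{-2}$ and $t(H)=\delta H/(n\log n)$.

\begin{lem}\label{L_near}
Let $H\ge1$, $t=t(H)\le1$, $\theta_0\in\cN$ and $\Psi_t(\theta_0)\le H$. There is $\theta^*\in\cN$ with $\Psi_t(\theta^*)=O(\delta H)$ and $\|\theta^*-\theta_0\|_\infty\le D:=CH\delta^{-1}\log n$.
\end{lem}

\begin{proof}
Put $\xi=\delta/\log n$. Any minimizer of $\Psi_{t'}(\theta)+\xi\|\theta-\theta'\|_\infty$ has $\|\nabla\Psi_{t'}\|_1\le\xi$, and hence $\hb\le2nt'+\xi$.

Let $\theta^1$ be a minimizer for $t'=\xi/n\le t$ and $\theta'=\theta_0$. Then $\|\theta^1-\theta_0\|_\infty\le H/\xi$ and $\Psi_{\xi/n}(\theta^1)\le-\log(1-3\xi)$. Next let $m(t')$ be the minimum value with $\theta'=\theta^1$. By Lemma~\ref{L_basic}(i), $m(2t')\le m(t')+3(2nt'+\xi)$. Starting from $t'=\xi/n$, we get $m(2t)=O(nt+\xi\log n)=O(\delta H)$. A minimizer $\theta^2$ at $2t$ is within $O(\delta H/\xi)$ of $\theta^1$. Take $\theta^*=N(\theta^2)$ and use \eqref{E_N}.
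\end{proof}

\section{Sampling}

\subsection{Mixing of the assignment chain}

The stationary law is
\[
\nu(\sigma)\propto\prod_uB_u(\sigma_u)\Big/\prod_vr_v(1)\cdots r_v(k_v),
\]
where $k_v$ is the number of particles at $v$. Write $r_u$ for the current rate of particle $u$. Let $D_uf$ be $f$ minus its average over resampling $\sigma_u$ from $B_u$. Then $\cL=\sum_ur_uD_u$ is minus the generator. If $\nu_u$ is the stationary law of the system without $u$, then
\begin{equation}\label{E_remove}
\nu(\sigma)r_u(\sigma)=c_uB_u(\sigma_u)\nu_u(\sigma_{-u}),\qquad c_u=\E r_u\in[\gamma,1].
\end{equation}
Let $f_{uv}$ be $D_uf$ evaluated at $\sigma_u=v$, viewed as a function on this smaller system. By \eqref{E_remove} the chain is reversible, with Dirichlet form
\[
\cE(f)=\ip{f,\cL f}=\sum_u\E[r_u(D_uf)^2]=\sum_{u,v}c_uB_u(v)\|f_{uv}\|_2^2.
\]
Norms and forms of $f_{uv}$ always refer to the smaller system.

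\begin{lem}\label{L_SP}
The spectral gap is at least $\gamma$. If all positive $B_u(v)$ are at least $b$, and $\Theta=13n/(\gamma^2b)$, then for all $f$ and all integers $j\ge0$,
\[
\cE(f)\ge\frac{j\gamma}2\big(\|f\|_2^2-\Theta^j\|f\|_1^2\big).
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{T_mix}]
First suppose that the hypothesis of Lemma~\ref{L_SP} holds. Let $y$ be the squared $L^2$ norm of the density at time $T$. Initially $y\le(\gamma b)^{-n}\le\Theta^n$. While $y\ge2\Theta^j$, the lemma gives $dy/dT\le-j\gamma y/2$. So $y$ falls to $2\Theta$ within time $\sum_{j\le n}2\log\Theta/(j\gamma)$. The spectral gap completes the mixing in further time $\gamma^{-1}\log(\Theta/\xi)$.

In general, discard the entries $B_u(v)<b=(\gamma\xi/n)^C$ and renormalize. Since $\nu(\sigma_u=v)\le B_u(v)/\gamma$, this changes $\nu$ by at most $\xi/4$. Except with probability $\xi/4$, every particle resamples by time $C\gamma^{-1}\log(n/\xi)$ and no discarded entry is drawn during the whole run. From that time on, the two chains can be coupled to agree.
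\end{proof}

\begin{proof}[Proof of Lemma~\ref{L_SP}]
We claim that
\begin{equation}\label{E_Boch}
\|\cL f\|_2^2\ge\gamma\cE(f)+\sum_{u,v}c_uB_u(v)\cE(f_{uv}).
\end{equation}
Expand the left side as $\sum_{u,u'}\E[r_ur_{u'}D_uf\,D_{u'}f]$. For $u\ne u'$, replace $r_{u'}$ by the rate of $u'$ after $u$ is removed. By \eqref{E_remove}, applied twice, $\sigma_u$ and $\sigma_{u'}$ are then integrated against $B_u\otimes B_{u'}$. Under this measure $D_u$ and $D_{u'}$ are commuting orthogonal projections, so $D_uf\,D_{u'}f$ may be replaced by $(D_{u'}D_uf)^2$. These terms add up to the last sum in \eqref{E_Boch}.

What remains is a sum over sites. A site with one particle $u$ contributes $r_v(1)^2(D_uf)^2$. A site with $k\ge2$ particles contributes
\[
r_v(k)\Big[r_v(k-1)\sum(D_uf)^2+(r_v(k)-r_v(k-1))\Big(\sum D_uf\Big)^2\Big],
\]
with sums over the particles there. In both cases this is at least $\gamma\sum r_u(D_uf)^2$. This proves \eqref{E_Boch}, and with it the bound on the gap.

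Now use induction on $j$, for all systems with at most $n$ particles. The case $j=0$ is trivial. Put $f_T=e^{-T\cL}f$ and $\lambda=\gamma+j\gamma/2$. By \eqref{E_remove}, $\sum_vc_uB_u(v)\|f_{uv}\|_1\le2\|f\|_1$, and so
\[
\sum_{u,v}c_uB_u(v)\|f_{uv}\|_1^2\le4n\|f\|_1^2/(\gamma b).
\]
Apply \eqref{E_Boch} to $f_T$, and the inductive hypothesis to each $(f_T)_{uv}$. Since $\frac d{dT}\cE(f_T)=-2\|\cL f_T\|_2^2$ and $\|f_T\|_1\le\|f\|_1$, we obtain
\[
\cE(f_T)\le e^{-2\lambda T}\cE(f)+4n\Theta^j\|f\|_1^2/(\gamma b).
\]
By the spectral gap,
\[
\|f\|_2^2\le2\int_0^{1/\gamma}\cE(f_T)\,dT+\gamma^{-1}\cE(f_{1/\gamma})+\|f\|_1^2
\le\Big(\frac1\lambda+\frac{e^{-2\lambda/\gamma}}\gamma\Big)\cE(f)+\Theta^{j+1}\|f\|_1^2.
\]
As $e^{-2x}\le1/(2x^2)$, the coefficient of $\cE(f)$ is at most $1/(\lambda-\gamma/2)=2/((j+1)\gamma)$.
\end{proof}

\subsection{Drawing pointed matchings}

Put $K=\log n$. A {\it table} is a list of stored slacks $\tilde s_e$, with a search tree for the edges at each vertex. It is {\it valid} for $\theta$ if $|\min(\tilde s_e,K)-\min(s_e,K)|\le1$ for all $e$. In that case
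\[
e^{-s_e}\le e^{1-\min(\tilde s_e,K)}\le e^2(e^{-s_e}+1/n).
\]
So a pointer can be drawn exactly, by rejection, in expected time $O(\log n)$. In the next two lemmas a valid table is given.

\begin{lem}\label{L_sample}
Let $\gamma=t^2/(1+t^2)\ge(\eps/n)^{O(1)}$. There is a procedure which, started from any matching, returns a pointed matching with law within $(\eps/n)^C$ of $\mu$. If the input has law $\rho$, its expected time is $\Ot(n+(\hb+\KL(\rho\|\mu))/\gamma)$.
\end{lem}

\begin{proof}
The particles are the rows. The sites are the columns and one resting site. Put $B_u(v)=t^2\lambda_{uv}$, with the remaining mass on the resting site. By \eqref{E_lambda}, two pointer draws give a sample from $B_u$. Let the rates be $1$ at the resting site and $(t^2+k-1)/(t^2+k)$ at a column. Then
\[
\nu(\sigma)\propto\prod_uB_u(\sigma_u)\prod_{v\in V}(1+k_v/t^2).
\]
Expanding the last product couples $\nu$ with $\mu$. Given $\sigma$, each column is matched to each of its particles with probability $1/(t^2+k_v)$. Given $M$, matched rows sit at their partners and free rows are placed according to $B_u$.

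Convert the input to an assignment, run the chain for the time in Theorem~\ref{T_mix}, convert back and draw pointers. The total jump rate at $\sigma$ equals $\E[h\mid\sigma]$. None of these operations increases relative entropy. So by the entropy inequality and Lemma~\ref{L_basic}(i), the mean jump rate never exceeds $\KL(\rho\|\mu)+2\hb$.
\end{proof}

The error bound holds for every input. So, by coupling, we may treat each output as an exact sample, independent of the past given the current parameters.

A single sample has its charge on few vertices. We also need dependent samples whose charges are spread out.

\begin{lem}\label{L_batch}
Let $n^{-2}\le t\le1$ and $k=\lceil1/t\rceil$. From a sample of $\mu$, in expected time $\Ot(\hb/t^2+n/t)$, one can produce a {\it batch} $\omega_1,\dots,\omega_k$, each with law $\mu$, such that the following holds with high probability. For each $w$ and each sign, the average number of charges of that sign at $w$ is $O((\pi_w^\pm+t)\log^2n)$.
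\end{lem}

\begin{proof}
Run the following chain on matchings for time $t^{-2}$. A free vertex takes its neighbor along $e$ at rate $t^2\lambda_e$, and the neighbor's partner, if any, becomes free. Each edge of the matching is removed at rate $2t^2$. This chain is reversible for $\mu$. By \eqref{E_lambda} it can be simulated with $2h+2t^2n$ attempts per unit time. Record it at $k$ independent uniform times, drawing fresh pointers each time.

By symmetry it suffices to consider positive charges. Keeping only the moves of rows, the Dirichlet form satisfies
\[
\cE(f)\ge\frac{t^2}2\sum_{v,M_*,u,u'}\mu(M_*)\lambda_{uv}\lambda_{u'v}\,[f(M_*+uv)-f(M_*+u'v)]^2.
\]
Here the column $v$ is free in $M_*$. Each of $u,u'$ is a free row or the symbol $\emptyset$, which adds no edge and has $\lambda_{\emptyset v}=1$.

Let $M,M'$ be independent, and let $a$ be a row that is free in $M$. Its component $P$ is $a=u_0,v_1,u_1,\dots$, with $u_{i-1}v_i\in M'$ and $v_iu_i\in M$. If it ends at $v_i$, put $u_i=\emptyset$. Letting $u_{i-1}$ take $v_i$, for $i=1,2,\dots$, gives a route $M=M_0,M_1,\dots$ ending at $M\oplus P$.

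Let $\alpha_i$ be the probability that $v_i$ is free once $u_0,v_1,\dots,u_{i-1}$ are deleted from the graph. When $P$ is explored from $a$, this is the conditional probability that it stops at $v_i$. Hence $\sum\alpha_i>J$ with probability at most $e^{1-J}$. We claim that
\begin{equation}\label{E_route}
\E\Big[1_a(M)\sum_i\frac{(f(M_i)-f(M_{i-1}))^2}{\alpha_i}\Big]\le\frac{2p_a}{t^2}\cE(f).
\end{equation}
Fix the data $(v,M_*,u,u')$ of a step, with $v=v_i$, $u=u_{i-1}$ and $u'=u_i$. Removing $M_*$, $uv$ and $u'v$ from the multiset $M+M'$ leaves a matching $M''$. It determines the pair $(M,M')$, whose probability is $\mu(M_*)\lambda_{uv}\lambda_{u'v}\mu(M'')$. In $M''$ the vertices $a$ and $v$ are free, and the edges $v_ju_j$, $j<i$, are present. For a given initial segment of $P$, such $M''$ have total probability
\[
\alpha_i\,\mu(a\text{ is free and }v_ju_j\text{ is present for all }j<i).
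\]
For different segments these last events are disjoint, since the segment is found by following $M_*$ and $M''$ from $a$ to $u$. Their probabilities therefore add up to at most $p_a$, which proves \eqref{E_route}.

Take $J=C\log n$. Call $M$ good if, for each of its free rows $a$, we have $\P(\sum\alpha_i>J\mid M)\le e^{-J/2}$. By Markov's inequality and stationarity, the chain visits only good matchings with high probability. Suppose that $f$ vanishes on the others. When $\sum\alpha_i\le J$, Cauchy--Schwarz gives
\[
f(M)^2\le2f(M\oplus P)^2+2J\sum_i(f(M_i)-f(M_{i-1}))^2/\alpha_i.
\]
Exchanging $P$ shows that $\E[1_a(M)f(M\oplus P)^2]=p_a\E f^2$. Therefore
\[
\E[1_af^2]\le(2p_a+e^{-J/2})\E f^2+4Jp_at^{-2}\cE(f).
\]
Let $Y(M)$ be the conditional mean number of positive charges at $w$, and put $\bar\pi=\pi_w^++t$. Multiply by the probability that $a$ points to $w$, and sum over $a$. We get
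\[
\E[Yf^2]\le2\bar\pi\E f^2+4J\bar\pi t^{-2}\cE(f).
\]
Let $\bar Y$ be the time average of $Y$. The Feynman--Kac formula for the chain killed outside the good set gives $\E[e^{\bar Y/(4J\bar\pi)};\text{not killed}]\le e^{1/(2J)}$. So $\bar Y=O(J^2\bar\pi)$ with high probability.

Given the trajectory, the $k$ recorded counts are independent with mean $\bar Y$. By Lemma~\ref{L_basic}(iv) they are all $O(\pi_w^++J)$ with high probability. A Chernoff bound for the truncated counts completes the proof.
\end{proof}

\section{The importance sampling algorithm}

The main step is the following.

\begin{thm}\label{T_stage}
Let $H\ge1$ and $t=t(H)\le1$. Suppose we are given polynomially bounded $\theta_0\in\cN$ with $\Psi_t(\theta_0)\le H$, and a sample from $\mu_{\theta_0,t}$. In expected time $n^{2+o(1)}$ one can find $\bar\theta$ with $\|\bar\theta-\theta_0\|_\infty=\Ot(H)$ and $\E\Psi_t(\bar\theta)=O(\delta H)$.
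\end{thm}

We prove this in Section~\ref{S_learn}, and first deduce Theorem~\ref{T_main}. Call a line segment in $(\theta,\log t)$ a {\it leg} if the following hold. The prices at its ends are normal and polynomially bounded. Along it, $t$ varies by a factor at most $2$ and satisfies $\eps/t=\Ot(n)$. At its ends, $\Psi\le H$ for a known $H=\Ot(n\min(t,1))$.

\begin{lem}\label{L_leg}
Given a sample at the start of a leg, in expected time $\Ot(n^2\eps^{-2})$ one can obtain a sample at its end, and an unbiased estimator of the ratio of the two values of $Z$ with relative variance at most $\eps^2$.
\end{lem}

\begin{proof}
Parametrize the leg by $x\in[0,1]$, and let $F(x)$ be the value of $\Psi$. Then $F$ is convex, and $0\le F\le H$. Hence $-H/x\le F'(x)\le H/(1-x)$.

For $a=1/4,1/8,\dots$, down to $(\eps/n)^C$, divide each of $[a,2a]$ and $[1-2a,1-a]$ into $m\ge2$ equal steps. Cover each of the two remaining end intervals by one step, over which all weights change negligibly. At each grid point $x$, draw a sample by Lemma~\ref{L_sample}, starting from the previous one. Record the ratio of its weight at the next point $x+\Delta$ to its weight at $x$.

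The product of these independent ratios is unbiased. The logarithm of its relative second moment is
\[
\sum_x[F(x+2\Delta)-2F(x+\Delta)+F(x)].
\]
On each of the $\Ot(1)$ intervals the sum telescopes to $O(H/m)$. So $m=\Ot(1+H\eps^{-2})$ suffices. Consecutive measures have relative entropy $O(H)$, and $\hb\le H$. Each sample thus costs $\Ot(n/\min(t,1))$, for a total of $\Ot(n^2\eps^{-2})$.

Each slack is affine in $x$ and nonnegative, so $|s_e'(x)|\le s_e(x)/\min(x,1-x)$. A table built at $x$ therefore stays valid within distance $\min(x,1-x)/(4K)$. Only $\Ot(1)$ tables are needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_main}]
Apply \ref{A_flow} to the assignment problem with weights $\lceil\log A_e\rceil$. This gives prices with nonnegative slacks, and a perfect matching whose slacks are at most $1$. Adding $\log n$ to the row prices gives $\theta^0\in\cN$. There are at most $(n+1)^n$ matchings, so $\Psi_t(\theta^0)\le H_0+2n\max(0,\log t)$, where $H_0=Cn\log n$.

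Put $H_j=2^{-j}H_0$ and $t_j=t(H_j)$, and let $J$ be such that $1\le H_J<2$. We construct $\theta^j\in\cN$ with $\Psi_{t_j}(\theta^j)\le H_j$. These define a path of $\Ot(1)$ legs. It starts at $\theta^0$ with $t$ of order $n/\eps$, and halves $t$ until it reaches $t_0$. It then passes from $(\theta^j,t_j)$ to $(\theta^j,t_{j+1})$ to $(\theta^{j+1},t_{j+1})$.

At the start of the path, $\sum_e\lambda_e\le n/t^2$. So the empty matching has probability $1-O(\eps^2/n)$. It serves as the first input, and $Z$ is $\prod_wx_w$ up to a factor $1+O(\eps^2/n)$.

Given $\theta^0,\dots,\theta^j$, follow the path so far, with $\eps=1/2$, to obtain a sample. Apply Theorem~\ref{T_stage}, and put $\theta^{j+1}=N(\bar\theta)$. By Markov's inequality and \eqref{E_N}, this succeeds with probability $1-O(\delta)$. All $O(\log n)$ stages succeed with probability $1-o(1)$.

Finally, extend the path by halving $t$ from $t_J$ down to about $c\eps t_J$. Each term of $Z-\per A$ has a factor $t^2$, so $\Psi_t(\theta^J)\le e^2(t/t_J)^2$ for $t\le t_J$. The new segments are thus legs, and at the end $Z=(1+O(c^2\eps^2))\per A$.

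Let $T$ be the initial value of $\prod_wx_w$ times the product of the estimators of Lemma~\ref{L_leg}, each run with $\eps$ divided by a power of $\log(n/\eps)$. Chebyshev's inequality gives the required accuracy with probability at least $0.9$. Stopping the algorithm when it exceeds a large multiple of its expected time bound gives the first claim.

For the second, apply Lemma~\ref{L_sample} repeatedly at $(\theta^J,t_J)$ until $h=0$. Each call costs $\Ot(n^2)$ and succeeds with probability about $e^{-2}$ or more. Conditioned on $h=0$, the measure $\mu$ is the target.
\end{proof}

\section{Learning the prices}\label{S_learn}

The proof of Theorem~\ref{T_stage} rests on two lemmas, which we prove afterwards. The first controls the noise. Write $\delta_w$ for the unit vector at $w$.

\begin{lem}\label{L_energy}
Let $G_1,\dots,G_R$ be weighted graphs on $W$ with all weighted degrees at most $\bar t$, and with Laplacians $L_i$. Suppose that
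\[
e_i=\sum_{a<b}f_i(a,b)(\delta_a-\delta_b),\qquad|f_i(a,b)|\le G_i(a,b).
\]
Then
\[
\sum_{i=1}^Re_i^\top(\bar tI+L_1+\dots+L_{i-1})^{-1}e_i\le C\bar t\,n\log n\,\log^2(2R).
\]
\end{lem}

The second puts a price on keeping the table valid.

\begin{lem}\label{L_table}
There is $\eta\in[(\log n)^{-O(1)},1/10]$ for which the following holds. Let $\theta_0\in\cN$, and let $\theta_1,\dots,\theta_R$ be chosen adaptively, with $\|\theta_i-\theta_{i-1}\|_\infty\le3\eta$. Suppose that $R$ and $\theta_0$ are polynomially bounded. One can maintain a valid table, and announce before $\theta_i$ is chosen a convex, positively homogeneous function $\Gamma_i$, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $\Gamma_i(\psi)\le2n\|\psi\|_1$, and $\Gamma_i(\zeta-\theta_{i-1})\le Cn^2\log n$ for all $\zeta\in\cN$;
\item $X:=Cn^2\log n+\sum_i\Gamma_i(\theta_i-\theta_{i-1})$ is nonnegative, and the total time is $\Ot(n^2+nR+X)$;
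\item $\Gamma_i$ is a linear function plus terms $\min_c\sum_wa_w|\psi_w-c|$ with $a_w\ge0$, having $\Ot(n)$ summands in all.
\end{enumerate}
\end{lem}

\subsection{The algorithm}

Write $\Psi=\Psi_t$, and translate coordinates so that $\theta_0=0$. Take $D$ and $\theta^*$ from Lemma~\ref{L_near}, and $\eta$ from Lemma~\ref{L_table}. Let $S$ be a large constant times $\log^2n$, and then let $\Lambda$ be a sufficiently large power of $\log n$. Put
\[
\alpha=\frac1{\Lambda D},\qquad R=\Big\lceil\frac1{\alpha\delta}\Big\rceil,\qquad\beta=\frac\delta D,\qquad\kappa=\frac t{8n},\qquad\bar t=6St.
\]
Thus $R=\Ot(H)$. Start with $y_0=u_1=0$ and $Q_0=\bar tI$, and draw a batch $\cB_0$ at $\theta_0$. We write $\hat g_i$ for the average of $q$ over the batch $\cB_i$. Round $i=1,\dots,R$ is as follows.

\begin{enumerate}
\item Draw a fresh batch $\cB_i'$ at $\theta_{i-1}$, and set it aside.
\item Put $p_i(z)=\kappa\Gamma_i(z-\theta_{i-1})$. Let $z_i$ minimize
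\[
\ip{y_{i-1}+\hat g_{i-1},z}+\tfrac\beta2z^\top Q_{i-1}z+p_i(z)
\]
over $\|z\|_\infty\le D$. Set $\theta_i=\theta_{i-1}+\alpha(z_i-\theta_{i-1})+u_i$.
\item Update the table and draw a fresh batch $\cB_i$ at $\theta_i$.
\item Superimpose $\cB_i$ with $\cB_i'$, and $\cB_i'$ with $\cB_{i-1}$, member by member. By \eqref{E_dipole}, $\hat g_i-\hat g_{i-1}$ is $1/k$ times the sum of the resulting dipoles. Regard each dipole as an edge of weight $1/k$.
\item Let $n_w^\pm$ be $1/k$ times the number of charges of each sign at $w$ in these batches, counting $\cB_i'$ twice. {\it Flag} $w$ if $n_w^+$ or $n_w^-$ exceeds $3St$. Let $u_{i+1}(w)$ be $-\eta$ in the first case, $\eta$ in the second, and $0$ if neither or both occur.
\item Discard the edges that meet flagged vertices. The rest form a graph $G_i$, with degrees at most $\bar t$ and Laplacian $L_i$. Let $e_i$ be $1/k$ times the sum of their dipoles. Set $y_i=e_i-\beta Q_{i-1}z_i$, and choose $Q_i\succeq Q_{i-1}$ with
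\begin{equation}\label{E_Q}
\bar tI+L_1+\dots+L_i\preceq Q_i\preceq3(\bar tI+L_1+\dots+L_i).
\end{equation}
\end{enumerate}
The output is $\bar\theta=(\theta_1+\dots+\theta_R)/R$.

We keep $Q_i$ sparse as follows. For each dyadic block of rounds, once it is complete, apply \ref{A_sparse} with $\xi=1/\log_2(2R)$ to the sum of the graphs stored for its two halves. Let $Q_i-\bar tI$ be the sum of the Laplacians of the blocks in the binary expansion of $i$. Then $Q_i$ is increasing, satisfies \eqref{E_Q}, and has $\Ot(n)$ nonzero entries.

Each batch is started from a new call to Lemma~\ref{L_sample}. After the batches at a given price we make one more call, whose output is used only as the input at the next price.

By induction $\|\theta_i\|_\infty\le D+\eta/\alpha=\Ot(H)$. Hence $\|\theta_i-\theta_{i-1}\|_\infty\le2\alpha D+2\eta\le3\eta$.

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{T_stage}]
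Write $g_i=\nabla\Psi(\theta_i)$, and let $\zeta$ be $\theta_0$ or $\theta^*$.

{\it Flags.} By Lemmas~\ref{L_batch} and \ref{L_basic}(iii), with high probability the counts in round $i<R$ satisfy $n_w^\pm\le S(\pi_w^\pm+t)$, where $\pi^\pm$ is taken at $\theta_{i+1}$. If $n_w^+>3St$ then $\pi_w^+>2t$. By Lemma~\ref{L_basic}(ii), $\pi_w^-<t/2$, and so
\[
g_{i+1}(w)\ge(\pi_w^++t)/2\ge\max\{t,(n_w^++n_w^-)/4S\}.
\]
Negative flags are symmetric. Let $O_{i+1}$ be the sum of $|g_{i+1}(w)|$ over the vertices flagged in round $i$, and put $O_1=0$. Then
\begin{equation}\label{E_flags}
\ip{g_i,u_i}=-\eta O_i,\qquad\|u_i\|_1\le\eta O_i/t.
\end{equation}
The weight discarded in round $i<R$ is at most $4SO_{i+1}$. In round $R$ its expectation is $O(\E\Psi(\theta_R))$.

{\it Regret.} We claim that
\begin{equation}\label{E_regret}
\sum_i[\ip{\hat g_{i-1}+e_i,z_i-\zeta}+p_i(z_i)-p_i(\zeta)]\le\frac\beta2\zeta^\top Q_R\zeta+\sum_i\Phi_{i-1}(e_i),
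\end{equation}
where $\Phi_i(y)=y^\top Q_i^{-1}y/2\beta$. By the optimality of $z_i$, the vector $y_i-y_{i-1}-\hat g_{i-1}-e_i$ is a subgradient at $z_i$ of $p_i$ restricted to the box. So the left side is at most $\sum_i\ip{y_i-y_{i-1},z_i-\zeta}$. The gradient of $\Phi_{i-1}$ at $y_i-e_i$ is $-z_i$. Hence
\begin{align*}
\Phi_i(y_i)\le\Phi_{i-1}(y_i)&=\Phi_{i-1}(y_i-e_i)-\ip{z_i,e_i}+\Phi_{i-1}(e_i)\\
&\le\Phi_{i-1}(y_{i-1})-\ip{z_i,y_i-y_{i-1}}+\Phi_{i-1}(e_i).
\end{align*}
Summing, and using $-\ip{y_R,\zeta}\le\Phi_R(y_R)+\frac\beta2\zeta^\top Q_R\zeta$, gives \eqref{E_regret}.

By Lemma~\ref{L_energy} and \eqref{E_Q}, the last sum in \eqref{E_regret} is $O(\bar tn\beta^{-1}\log^3n)$. This is $O(\delta RH)$ by the choice of $\Lambda$. Next, $\kappa n^2\log n=\delta H/8$. So Lemma~\ref{L_table} gives $p_i(\zeta)=O(\delta H)$. Also $\alpha(z_i-\theta_{i-1})=\theta_i-\theta_{i-1}-u_i$, so subadditivity of $\Gamma_i$ and \eqref{E_flags} give
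\begin{equation}\label{E_pen}
\sum_ip_i(z_i)\ge\frac{\kappa X}\alpha-O\Big(\frac{\delta H}\alpha\Big)-\frac\eta{4\alpha}\sum_iO_i.
\end{equation}

{\it Convexity.} We have $(1-\alpha)(\theta_i-\theta_{i-1})=\alpha(z_i-\theta_i)+u_i$ and $\Psi(\theta_i)-\Psi(\theta_{i-1})\le\ip{g_i,\theta_i-\theta_{i-1}}$. Together with the definition of $\Br$, these give
\begin{multline}\label{E_conv}
\sum_i[\Psi(\theta_i)-\Psi(\zeta)+\Br(\zeta,\theta_i)]+\frac{1-\alpha}\alpha[\Psi(\theta_R)-\Psi(\theta_0)]+\frac\eta\alpha\sum_iO_i\\
\le\sum_i\ip{g_i,z_i-\zeta}.
\end{multline}
Since $z_i$ is chosen before $\cB_i$ is drawn, in expectation we may replace $g_i$ by $\hat g_i$ on the right. Replacing $\hat g_i$ by $\hat g_{i-1}+e_i$ then costs at most $4D$ times the discarded weight. As $1/\alpha=\Lambda D$, these costs and the last term of \eqref{E_pen} are absorbed by the terms in $O_i$ and $\Psi(\theta_R)$ on the left of \eqref{E_conv}. Finally, $\Psi(\theta_0)/\alpha\le\delta RH$. Altogether,
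\begin{equation}\label{E_master}
\E\Big[\sum_i\big(\Psi(\theta_i)+\Br(\zeta,\theta_i)\big)+\frac{\kappa X}\alpha\Big]\le R\Psi(\zeta)+\frac\beta2\E\,\zeta^\top Q_R\zeta+O(\delta RH).
\end{equation}

{\it Accuracy.} Taking $\zeta=\theta_0=0$ in \eqref{E_master} shows that
\begin{equation}\label{E_first}
\E\sum_i\big(\Psi(\theta_i)+\Br(\theta_0,\theta_i)\big)=O(RH),\qquad\E X=\Ot(n^2).
\end{equation}
Now take $\zeta=\theta^*$. For any dipole $b$ and any $\theta$,
\[
\ip{\theta^*,b}^2\le2D\big(|\ip{\theta^*-\theta,b}|+|\ip{\theta_0-\theta,b}|\big).
\]
The batches $\cB_{i-1}$ and $\cB_i'$ are independent given the history before $\cB_{i-1}$. The batches $\cB_i'$ and $\cB_i$ are independent given $\theta_{i-1}$ and $\theta_i$, because $\cB_i'$ is not used to choose $\theta_i$. So Lemma~\ref{L_breg} applies to both superpositions, with $\theta=\theta_{i-1}$ and $\theta=\theta_i$ respectively. Note also that $\Br(\theta^*,\theta_0)=O(HD)=O(RH)$. Using \eqref{E_Q}, \eqref{E_first} and $\beta D=\delta$, we find
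\[
\beta\,\E\,\theta^{*\top}Q_R\theta^*\le C\delta\bar tnD+C\delta\,\E\sum_i\Br(\theta^*,\theta_i)+O(\delta RH).
\]
The first term on the right is $O(\delta RH)$. The second is absorbed by the left side of \eqref{E_master}. Since $\Psi(\theta^*)=O(\delta H)$, we conclude that $\E\sum_i\Psi(\theta_i)=O(\delta RH)$. By convexity, $\E\Psi(\bar\theta)=O(\delta H)$.

{\it Time.} The relative entropy between the measures at $\theta_{i-1}$ and $\theta_i$ is at most $\ip{g_i-g_{i-1},\theta_i-\theta_{i-1}}=O(\Psi(\theta_i))$. So the sampling and superposition in round $i$ take expected time $\Ot(\E\Psi(\theta_i)/t^2+n/t)$. By \eqref{E_first} the total is $\Ot(RH/t^2+Rn/t)=\Ot(n^2)$. The table costs $\Ot(n^2)$, by \eqref{E_first} and Lemma~\ref{L_table}. Each $G_i$ has $\Ot(n)$ edges, so maintaining $Q_i$ costs $\Ot(nR)$. Lastly, each $z_i$ is found in time $n^{1+o(1)}$ by Lemma~\ref{L_solve}, and $R=\Ot(n)$.
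\end{proof}

\subsection{Accumulated energy}

\begin{proof}[Proof of Lemma~\ref{L_energy}]
By scaling, assume that $\bar t=1$. Put $J=\lceil\log_2(2R)\rceil$. For $0\le j<J$, define doubly stochastic matrices by
\[
K_0^j=I,\qquad K_i^j=(I-2^{-j-1}L_i)K_{i-1}^j.
\]
Put $K_i^J=I$. For distributions $p,p'$, write $d(p,p')^2=\sum_x(\sqrt{p(x)}-\sqrt{p'(x)})^2$. Let $d_{ij}(a,b)$ be this distance between rows $a$ and $b$ of $K_{i-1}^j$.

First we show that
\begin{equation}\label{E_ent}
\sum_i\sum_{a<b}G_i(a,b)d_{ij}(a,b)^2\le C2^jn\log n.
\end{equation}
This is clear for $j=J$. For $j<J$, row $a$ of $K_i^j$ is a mixture of the old row $a$ and its midpoints with the old rows $b$, the latter having weights $2^{-j}G_i(a,b)$. The entropy of the midpoint of $p$ and $p'$ exceeds their average entropy by at least $d(p,p')^2/4$. By concavity, the sum of the row entropies increases in step $i$ by at least $c2^{-j}$ times the inner sum in \eqref{E_ent}. This sum of entropies lies in $[0,2n\log2n]$, giving \eqref{E_ent}.

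Next, fix $i$ and $\psi\in\R^W$, and put $\|\psi\|_*^2=\psi^\top(I+L_1+\dots+L_{i-1})\psi$. We show that
\begin{equation}\label{E_disp}
\sum_{a,x}K_{i-1}^j(a,x)(\psi_a-\psi_x)^2\le2^{1-j}\|\psi\|_*^2.
\end{equation}
(This is a version of the union bound for products of projections \cite{Gao}.) For $j<J$, put $M_l=2^{-j-1}L_l$ and $\psi_l=K_l^j\psi$, so that $0\preceq M_l\preceq I$. The left side is $2\Delta$, where
\[
\Delta=\ip{\psi,\psi-\psi_{i-1}}=\sum_{l<i}\ip{\psi,M_l\psi_{l-1}}.
\]
Since $(I-M_l)^2\preceq I-M_l$,
\[
\sum_{l<i}\ip{\psi_{l-1},M_l\psi_{l-1}}\le\|\psi\|_2^2-\|\psi_{i-1}\|_2^2\le2\Delta.
\]
Cauchy--Schwarz gives $\Delta\le2\sum_{l<i}\ip{\psi,M_l\psi}$, and \eqref{E_disp} follows.

Now drop the subscript $i-1$ and write
\[
\psi=K^0\psi+\sum_{j<J}(K^{j+1}-K^j)\psi.
\]
The $j$th difference, evaluated at $a$, is the mean of $\psi_x-\psi_{x'}$ under the product of the rows $a$ of $K^{j+1}$ and $K^j$. Let $V_j(a)$ be the corresponding second moment. By \eqref{E_disp}, $\sum_aV_j(a)\le C2^{-j}\|\psi\|_*^2$.

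For any function $F$ we have $|\E_pF-\E_{p'}F|^2\le2d(p,p')^2(\E_pF^2+\E_{p'}F^2)$. Moreover $d^2$ is subadditive over products. By Cauchy--Schwarz and the degree bound,
\begin{align*}
\ip{e_i,(K^{j+1}-K^j)\psi}^2&\le\sum_{a<b}G_i(a,b)\big(d_{i,j+1}^2+d_{ij}^2\big)(a,b)\cdot2\sum_aV_j(a)\\
&\le C2^{-j}\|\psi\|_*^2\sum_{a<b}G_i(a,b)\big(d_{i,j+1}^2+d_{ij}^2\big)(a,b).
\end{align*}
The term $K^0\psi$ is treated in the same way with $F=\psi$, since its second moments add up to $\|\psi\|_2^2\le\|\psi\|_*^2$. Taking the supremum over $\psi$, the $i$th term in the lemma is at most
\[
C(J+1)\sum_{j\le J}2^{-j}\sum_{a<b}G_i(a,b)d_{ij}(a,b)^2.
\]
Sum over $i$ and apply \eqref{E_ent}.
\end{proof}

\subsection{Maintaining the table}

\begin{proof}[Proof of Lemma~\ref{L_table}]
Put $\ell(s)=\max(1,s-K)$ and $\ell_e=\ell(\tilde s_e)$. Initially $\tilde s_e=s_e(\theta_0)$. Edge $e$ is in class $j$ if $2^j\le\ell_e<2^{j+1}$. Apply \ref{A_exp} to each of the $O(\log n)$ classes. For a piece $Y$ in class $j$, put
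\[
D_Y(\psi)=2^{-j-1}\min_c\sum_w\deg_Y(w)|\psi_w-c|.
\]
Using the tolerances and pieces in force before round $i$, define
\[
\|\psi\|_i=\sum_{e=uv}\frac{|\psi_u-\psi_v|}{\ell_e},\qquad
\Gamma_i(\psi)=-\sum_{e=uv}\frac{\psi_u-\psi_v}{\ell_e}+\phi\sum_YD_Y(\psi).
\]
This has the form in (iii). The triangle inequality, and the conductance bound applied to the level sets of $\psi$, give
\begin{equation}\label{E_cheeger}
\tfrac12\|\psi\|_i\le\sum_YD_Y(\psi)\le\phi^{-1}\|\psi\|_i.
\end{equation}

Put $\xi=\phi/16$ and $\eta=\xi/6$, so that a slack moves by at most $\xi$ in one round. To {\it check} an edge, compute $s_e$. If $|s_e-\tilde s_e|\ge\xi\ell_e/2$, {\it refresh} the edge: set $\tilde s_e=s_e$, delete it from its class, and insert it into its new class. An edge is checked whenever it is placed in a new piece.

In addition, each vertex $w$ of each piece $Y$ has a counter. In round $i$ it increases by $|\psi_w-c|$, where $\psi=\theta_i-\theta_{i-1}$ and $c$ is the minimizer in $D_Y(\psi)$. When it reaches $\xi2^j/4$, we check all edges of $Y$ at $w$ and reset it. The change in a slack since its last check is at most the sum of the counters at its two ends. So after every round $|s_e-\tilde s_e|\le\xi\ell_e$, and the table is valid.

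By \eqref{E_cheeger}, $\Gamma_i(\psi)\le2\sum_{uv}(\psi_v-\psi_u)_+/\ell_{uv}\le2n\|\psi\|_1$. If $\psi=\zeta-\theta_{i-1}$ with $\zeta\in\cN$, then
\[
\psi_v-\psi_u=s_e(\theta_{i-1})-s_e(\zeta)\le s_e(\theta_{i-1})\le(K+2)\ell_e.
\]
This proves (i).

For (ii), put $\cV=\sum_i\|\theta_i-\theta_{i-1}\|_i$ and $F(s)=\int_0^sdx/\ell(x)$. From one refresh to the next, or to the end of the run, a slack changes by some $\Delta$ with $|\Delta|\le2\xi\ell_e$. Since $\ell$ is $1$-Lipschitz, $\Delta/\ell_e$ differs from the change in $F(s_e)$ by at most $4\xi|\Delta|/\ell_e$. Initially $F(s_e)\ge0$, and finally $F(s_e)\le C\log n$. Hence the linear parts of the $\Gamma_i(\theta_i-\theta_{i-1})$ add up to at least $-Cn^2\log n-4\xi\cV$. By \eqref{E_cheeger}, the other parts add up to at least $\phi\cV/2$. Thus $X\ge\phi\cV/4$.

There are at most $2\cV/\xi$ refreshes. Each costs $\Ot(1)$ amortized time, including the checks of newly placed edges and the update of the linear part of $\Gamma_i$. Degrees within a piece only decrease, so by \eqref{E_cheeger} the counters cause $O(\cV/\xi\phi)$ checks. Initialization costs $\Ot(n^2)$, and the remaining work is $\Ot(n)$ per round.
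\end{proof}

\appendix

\section{Supplementary results}

\begin{lem}\label{L_solve}
The vector $z_i$ can be computed to within $n^{-C}$ in time $n^{1+o(1)}$.
\end{lem}

\begin{proof}
Treat the centers $c$ in $\Gamma_i$ as further variables, and add a variable fixed at $0$. The objective is then a sum of $\Ot(n)$ convex functions, each of a difference of two variables. Each is quadratic or piecewise linear, the constraints are bounds on differences, and all data are polynomially bounded.

Expand about a feasible point. The change in the objective is a convex piecewise linear function of the increment, plus a weighted sum of squares $x^2$ of its differences. Replace each $x^2$ by its linear interpolant at $0$ and the points $\pm2^l\xi$, $l\ge0$, where $\xi$ is polynomially small. The interpolant lies between $x^2$ and $2x^2+\xi^2$. The new problem is the linear programming dual of a minimum cost flow problem with $\Ot(n)$ arcs. After rounding the data to polynomial precision, \ref{A_flow} solves it.

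Testing the new problem with half of the true optimal increment shows that its solution at least halves the optimality gap, up to rounding errors. So $O(\log n)$ repetitions make the gap polynomially small. The objective is $\beta\bar t$-strongly convex in $z$, so the same is true of the distance to $z_i$.
\end{proof}

Such an error changes $y_i$, and the subgradient inequality used for \eqref{E_regret}, by polynomially small amounts. These errors add up over the rounds and are negligible.

\end{document}
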